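\documentclass[12pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\addtokomafont{disposition}{\rmfamily}

\swapnumbers
\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{prop}[satz]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\LL}{\Delta_{\mathrm{L}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title{Yamabe invariants, Perelman's entropy and stable Einstein metrics}
\author{Claude}
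\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We show that the Yamabe constant of a closed Riemannian manifold is bounded below in terms of Perelman's $\nu$-entropy, with the Euclidean constant. Together with a surgery theorem for the entropy, this gives $Y(M)\geq(9/2e^2)^{2/n}\,Y(S^n)$ for the Yamabe invariant of every simply connected manifold of dimension $n\geq5$ that admits positive scalar curvature. It follows that in dimensions $n\geq18$ the round sphere is the only simply connected, dynamically stable Einstein manifold of positive scalar curvature which realizes its Yamabe invariant.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In 1960 Hidehiko Yamabe proposed a minimax scheme for finding \emph{Einstein metrics}, the solutions of $\Ric=Eg$, on a closed manifold $M$ of dimension $n\geq3$. The normalized Einstein--Hilbert functional is first minimized over a conformal class, and the result is then maximized:
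\[Y(M,[g])=\inf_{\tilde g\in[g]}\Vol(\tilde g)^{\frac{2-n}{n}}\int_M\scal_{\tilde g}\vol_{\tilde g},\qquad Y(M)=\sup_{[g]}Y(M,[g]).\]
These numbers are the \emph{Yamabe constant} and the \emph{Yamabe invariant}. They never exceed $Y(S^n)$. Every Einstein metric solves the first half of the problem, and it is called \emph{supreme} if it also solves the second. For $E>0$, the known supreme metrics are the standard ones on $S^n$, on $\CP^2$ \cite{LeB} and on $\RP^3$ \cite{BN}.

The local version of this property is decided by the Lichnerowicz Laplacian $\LL$. An Einstein metric is \emph{stable} if $\LL>2E$ on traceless transverse tensors, and \emph{unstable} if $\LL$ has an eigenvalue below $2E$ there. Stable metrics are local maxima of the Yamabe constant, while unstable ones are not \cite{BWZ}. The Ricci flow leads to a related notion. A metric with $E>0$ is \emph{dynamically stable} precisely if it is a local maximum of Perelman's entropy $\nu$. Unless it is a round sphere, its first positive Laplace eigenvalue then satisfies $\lambda_1\geq2E$ \cite{CHI,Kr}.

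For four decades the only known stable metrics with $E>0$ were locally symmetric. Schwahn \cite{Sch} then found more than a hundred others among the standard homogeneous spaces, and E.~Lauret and Tolcachier \cite{LT} verified $\lambda_1>2E$ for them. There is thus a large supply of local maxima, and one would like to know whether they are global ones. For standard homogeneous metrics this question is raised by J.~Lauret and Will \cite{LW}; see \cite[Sec.~2.2]{SS} for the general context.

The obstacle is that positive Yamabe invariants are hard to estimate. The main tool is the surgery formula of Ammann, Dahl and Humbert \cite{ADH1}, which extends Kobayashi's result on connected sums \cite{Ko}. For simply connected manifolds of positive scalar curvature it gives $Y(M)>45.1$ if $n=5$ and $Y(M)>49.9$ if $n=6$ \cite{ADH3}. In higher dimensions explicit bounds are known for $2$-connected manifolds \cite{ADH2}. The restriction comes from surgeries of codimension three.

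The purpose of this article is to estimate the Yamabe invariant by way of the entropy, which behaves much better under products and partitions of unity. We prove the following.
\begin{itemize}
\item Every closed Riemannian manifold with $n\geq3$ and $\nu(g)>-\infty$ satisfies
\[Y(M,[g])\geq e^{2\nu(g)/n}\,Y(S^n)\]
(Theorem~\ref{yamabe}).
\item Every closed, simply connected manifold with $n\geq5$ that admits positive scalar curvature satisfies
\[Y(M)\geq\Big(\frac{9}{2e^2}\Big)^{2/n}Y(S^n),\qquad\frac9{2e^2}=0.6090\ldots\]
(Theorem~\ref{lower}). For $n=5,6$ this gives $64.7$ and $81.6$, compared with $Y(S^5)\approx79.0$ and $Y(S^6)\approx96.3$.
\item A closed, simply connected Einstein manifold with $n\geq18$ and $\lambda_1\geq2E>0$ is never supreme. In these dimensions the round sphere is therefore the only simply connected Einstein manifold with $E>0$ that is both dynamically stable and supreme (Theorem~\ref{main}).
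\end{itemize}
In particular none of Schwahn's stable examples is supreme, apart from two round spheres (Corollary~\ref{standard}). We also find that $\CP^2$ is the only supreme K\"ahler--Einstein manifold with $E>0$ and $n\geq4$ (Corollary~\ref{kaehler}).

It is known that entropy bounds imply Sobolev inequalities with some constant \cite{Ye,Zh}. The point of Theorem~\ref{yamabe} is that nothing is lost in this passage, which to our knowledge is new. Its proof represents a test function as a superposition of Gaussian-like functions. A similar device is used for Beckner inequalities in \cite{BGS}. The route from a surgery theorem to a lower bound, through bundles of projective planes, is taken from \cite{GL,St,ADH1}.

After the preliminaries in Sec.~\ref{sec:prelim} we prove Theorem~\ref{yamabe} in Sec.~\ref{sec:estimate}. We estimate the entropy of cones in Sec.~\ref{sec:cones} and use them as models for surgery in Sec.~\ref{sec:surgery}. In Sec.~\ref{sec:volume} we bound the volume of an Einstein manifold with $\lambda_1\geq2E$. The results are assembled and discussed in Sec.~\ref{sec:results}.

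\section{Preliminaries}
\label{sec:prelim}

\subsection{The Yamabe constant}

Writing the metrics in $[g]$ as $u^{4/(n-2)}g$ with $u>0$, one has
\[Y(M,[g])=\inf_u\frac{\int_M\big(4\frac{n-1}{n-2}|\nabla u|^2+\scal u^2\big)}{\|u\|^2_{L^{2n/(n-2)}}},\qquad Y(S^n)=4\pi n(n-1)\Big(\frac{\Gamma(n/2)}{\Gamma(n)}\Big)^{2/n}.\]
If $g$ is Einstein with $E>0$, we rescale it to $E=n-1$ and let $V(g)$ be the ratio of its volume to that of the unit sphere. By Obata's theorem,
\begin{equation}
Y(M,[g])=V(g)^{2/n}\,Y(S^n).\label{obata}
\end{equation}

\subsection{Perelman's entropy}

Let $(X^n,g)$ be a Riemannian manifold, not necessarily connected or complete. A \emph{test function} is a nonzero Lipschitz function with compact support. For a test function $v$ with $L^2$-norm $\|v\|$ we put
\begin{gather*}
\F(v)=\int_X\big(4|\nabla v|^2+\scal v^2\big),\qquad\Ent(v)=\int_X\frac{v^2}{\|v\|^2}\log\frac{v^2}{\|v\|^2},\\
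\N(v)=2\pi en\,\|v\|^2\,e^{2\Ent(v)/n},
\end{gather*}
and we set $\N(0)=0$. The entropy of \cite{Pe} is
\[\nu(g)=\inf\Big\{\tau\F(v)-\Ent(v)-\frac n2\log(4\pi\tau)-n\ \Big|\ \tau>0,\ \|v\|=1\Big\}.\]
We work with the \emph{density} $\Theta(g)=e^{\nu(g)}$, which is invariant under scaling. Minimizing over $\tau$ shows that, for $\theta>0$,
\[\Theta(g)\geq\theta\quad\Longleftrightarrow\quad\F(v)\geq\theta^{2/n}\N(v)\ \text{ for all test functions }v.\]
The Euclidean logarithmic Sobolev inequality says that $\Theta(\R^n)=1$. For a closed manifold $M$ we write $\Theta(M)=\sup_g\Theta(g)$. The symbol $\Theta(g_n)$ refers to the round metric $g_n$ on $S^n$.

To absorb cut-off errors we need a second inequality. Given a continuous function $h>0$ on $X$, we call $(X,g,h)$ \emph{$\theta$-admissible} if
\begin{equation}
\F(v)\geq\max\Big\{\theta^{2/n}\N(v),\ \int_Xhv^2\Big\}\qquad\text{for all test functions }v.\label{adm}
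\end{equation}
This property is preserved under the rescaling $(g,h)\mapsto(c^2g,c^{-2}h)$.

\subsection{Einstein manifolds and products}

The next two lemmas are well known.

\begin{lem}
\label{einstein}
If $(M^n,g)$ is closed, connected and Einstein with $E>0$, then $\Theta(g)=\Vol(g)\,(E/2\pi e)^{n/2}=V(g)\,\Theta(g_n)$.
\end{lem}
\begin{proof}
For $\|v\|=1$, the dimensional logarithmic Sobolev inequality \cite[Thm.~6.8.1]{BGL} states that
\[\Ent(v)+\log\Vol(g)\leq\frac n2\log\Big(1+\frac4{nE}\int_M|\nabla v|^2\Big)=\frac n2\log\frac{\F(v)}{nE}.\]
Constant functions give equality.
\end{proof}

The standard metrics on $S^2$, $\CP^2$ and $\HP^2$ thus have the densities
\[\frac2e=0.735\ldots,\qquad\theta_0:=\frac9{2e^2}=0.609008\ldots,\qquad\frac{(8/e)^4}{120}=0.625\ldots\]
Stirling's formula $\Gamma(x+\frac12)=\sqrt{2\pi}\,(x/e)^xe^{-\vartheta/(24x)}$, where $0<\vartheta<1$, gives
\begin{equation}
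\sqrt2\,\Big(1-\frac1m\Big)^{m/2}<\Theta(g_m)<\sqrt2\,e^{1/(12m)}\Big(1-\frac1m\Big)^{m/2}.\label{stirling}
\end{equation}
In particular $2/e\leq\Theta(g_m)<\sqrt{2/e}$ for all $m\geq2$.

\begin{lem}
\label{product}
If $(X^j,g,h)$ is $\theta$-admissible, then so is $\R^k\times X$ with the product metric and the same function $h$.
\end{lem}
\begin{proof}
Let $k\geq1$, $\|v\|=1$ and $\phi(y)=\|v(y,\cdot)\|$. Then $\Ent(v)=H_1+H_2$, where $H_1=\Ent(\phi)$ and $H_2=\int\phi^2\,\Ent(v(y,\cdot))\,dy$. Moreover
\[\F(v)\geq4\int_{\R^k}|\nabla\phi|^2+\int_{\R^k}\F(v(y,\cdot))\,dy.\]
This is at least $\int hv^2$. By Jensen's inequality it is also at least
\[2\pi e\big(k\,e^{2H_1/k}+j\,\theta^{2/j}e^{2H_2/j}\big)\geq\theta^{2/(k+j)}\N(v),\]
where the last step is the inequality of arithmetic and geometric means.
\end{proof}

\section{An estimate for the Yamabe constant}
\label{sec:estimate}

We begin with an inequality in one variable. A dot denotes $d/dt$.

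\begin{lem}
\label{oned}
Let $n\geq3$. Let $p>0$ be a smooth, bounded probability density on $\R$ such that $e^{-nt}p(t)$ has a finite positive limit as $t\to-\infty$. Then
\[\int_\R p^{1-2/n}\exp\Big(\frac{2\dot p}{np}\Big)\,dt\geq\frac{2e}{n-2}\,\Gamma(n/2)^{2/n}.\]
\end{lem}
\begin{proof}
Define functions $\xi(t)>0$ and $q(t)$ by
\[\int_0^{\xi(t)}\frac{x^{n/2-1}e^{-x}}{\Gamma(n/2)}\,dx=\int_{-\infty}^tp,\qquad q=\frac{\xi^{n/2}e^{-\xi}}{\Gamma(n/2)}.\]
Then $\dot\xi/\xi=p/q$ and $\dot q/p=\frac n2-\xi$. Consider
\[L=\exp\frac2n\Big(\frac{\dot p}p-\log p\Big),\qquad L_0=\exp\frac2n\Big(\frac{\dot q}p-\log q\Big)=\frac{e\,\Gamma(n/2)^{2/n}}{\xi},\]
and note that $\dot L_0=-L_0\,p/q$. The inequalities $e^x\geq1+x$ and $\log(p/q)\leq(p-q)/q$ yield
\[pL\geq pL_0+\frac2nL_0\Big(\dot p-\dot q-\frac pq(p-q)\Big)=pL_0+\frac2n\,\frac d{dt}\big(L_0\,(p-q)\big).\]
The product $L_0(p-q)$ tends to zero at both ends. Indeed, as $t\to\infty$ we have $\xi\to\infty$ while $p$ and $q$ stay bounded. As $t\to-\infty$, the function $\xi$ is comparable to $e^{2t}$, and $p,q$ are comparable to $e^{nt}$. Hence
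\[\int_\R pL\,dt\geq\int_\R pL_0\,dt=e\,\Gamma(n/2)^{2/n}\int_0^\infty\frac{x^{n/2-2}e^{-x}}{\Gamma(n/2)}\,dx=\frac{2e}{n-2}\,\Gamma(n/2)^{2/n}.\qedhere\]
\end{proof}

\begin{satz}[Entropy Estimate]
\label{yamabe}
Let $(M^n,g)$ be closed, with $n\geq3$ and $\Theta(g)>0$. Then
\[Y(M,[g])\geq\Theta(g)^{2/n}\,Y(S^n).\]
\end{satz}
\begin{proof}
Let $u>0$ be smooth and put $w=u^{-2/(n-2)}$. We normalize $u$ by
\[\Gamma(n)\int_Mu^{2n/(n-2)}=\Gamma(n)\int_Mw^{-n}=1\]
and use the test functions $v_s=e^{-sw/2}$ for $s>0$. They satisfy
\[\F(v_s)=\int_M\big(s^2|\nabla w|^2+\scal\big)\,e^{-sw}.\]
Since $|\nabla u|^2=\frac{(n-2)^2}4w^{-n}|\nabla w|^2$, integration in $s$ produces the conformal Laplacian:
\begin{align}
\int_0^\infty s^{n-3}\F(v_s)\,ds&=\int_M\big(\Gamma(n)\,w^{-n}|\nabla w|^2+\Gamma(n-2)\scal w^{2-n}\big)\notag\\
&=\Gamma(n-2)\int_M\Big(4\,\frac{n-1}{n-2}|\nabla u|^2+\scal u^2\Big).\label{mix}
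\end{align}
Now let $Z(s)=\|v_s\|^2=\int_Me^{-sw}$, so that $\Ent(v_s)=sZ'/Z-\log Z$. Put $s=e^t$ and $p(t)=s^nZ(s)$. Then $\int p\,dt=\Gamma(n)\int_Mw^{-n}=1$. The function $p$ is bounded, and $e^{-nt}p\to\Vol(g)$ as $t\to-\infty$. From $\dot p/p=n+sZ'/Z$ we obtain
\[s^{n-2}\N(v_s)=\frac{2\pi n}e\,p^{1-2/n}\exp\Big(\frac{2\dot p}{np}\Big).\]
By Lemma~\ref{oned}, the left hand side of \eqref{mix} is therefore at least
\[\Theta(g)^{2/n}\int_\R s^{n-2}\N(v_s)\,dt\geq\Theta(g)^{2/n}\,\frac{4\pi n}{n-2}\,\Gamma(n/2)^{2/n}.\]
It remains to divide by $\Gamma(n-2)\,\|u\|^2_{L^{2n/(n-2)}}=\Gamma(n-2)\,\Gamma(n)^{2/n-1}$.
\end{proof}

For $w=1+|x|^2$ on $\R^n$ the $v_s$ are Gaussians and $p=q$, so every step above is an equality. We also note that $\nu$ is nondecreasing along a Ricci flow $g_t$ on a closed manifold \cite{Pe}. Thus $Y(M,[g_t])\geq\Theta(g_0)^{2/n}Y(S^n)$ for all $t\geq0$, whenever the initial metric $g_0$ has positive density.

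\section{The entropy of cones}
\label{sec:cones}

Fix $m\geq2$. For $c\in[0,1]$ let $C_c$ be the manifold $\R\times S^m$ with the metric
\[f^2(ds^2+g_m),\qquad f=e^{cs}.\]
Then $C_0$ is a cylinder. For $c>0$, the substitution $r=f/c$ turns $C_c$ into the cone $dr^2+c^2r^2g_m$, and $C_1$ is punctured Euclidean space. The products $\R^k\times C_c$ are conformal to the model spaces of \cite{ADH1}. We need a bound that is uniform in $c$ and $m$. Put
\[\theta_1=\sqrt{0.7}\cdot\frac2e=0.615\ldots>\theta_0.\]

\begin{prop}
\label{cone}
For every $c\in[0,1]$, the space $C_c$ with $h=f^{-2}$ is $\theta_1$-admissible.
\end{prop}
\begin{proof}
For $c=0$ this follows from Lemma~\ref{product}. Let $c>0$. The scalar curvature is $m(m-1)(1-c^2)f^{-2}$, and Hardy's inequality gives $4\int(\partial_rv)^2\geq(m-1)^2c^2\int f^{-2}v^2$. Hence $\F(v)\geq(m-1)^2\int f^{-2}v^2$. It remains to prove $\Theta(C_c)\geq\sqrt{0.7}\,\Theta_m$, where $\Theta_m=\Theta(g_m)$.

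We identify $C_c$ with $\R^{m+1}\setminus\{0\}$, and from now on integrate with respect to the Euclidean measure. Let $\int v^2=1$, so that $c^{-m/2}v$ has unit norm on $C_c$. Define
\[A=4\int|\nabla v|^2,\qquad B=\int r^{-2}\big(4|\nabla^{S^m}v|^2+m(m-1)v^2\big),\qquad\beta=c^{-2}\geq1.\]
Let $v_r$ be the restriction of $v$ to the Euclidean sphere of radius $r$, and put
\[\phi(r)=\|v_r\|,\qquad x=\exp\Big(2\int\phi^2\log\phi^2\,dr\Big),\qquad y=\exp\Big(\frac2m\int\phi^2\,\Ent(v_r)\,dr\Big).\]
On $C_c$ we then have
\[\F(c^{-m/2}v)=A+(\beta-1)B,\qquad\N(c^{-m/2}v)=2\pi e(m+1)\big(x(\beta y)^m\big)^{\frac1{m+1}}.\]
We use three inequalities:
\begin{gather*}
A\geq2\pi e(m+1)(xy^m)^{\frac1{m+1}},\qquad B\geq2\pi em\,\Theta_m^{2/m}\,y,\\
A\geq2\pi e\,x+\frac{m-2}{m-1}B.
\end{gather*}
The first is $\Theta(\R^{m+1})=1$. The second follows from $B=\int\F(v_r)\,dr$ and Jensen's inequality. For the third, observe that
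\[4\int(\partial_rv)^2\geq4\int\Big(\phi'-\frac m{2r}\phi\Big)^2dr=4\int\phi'^2\,dr+m(m-2)\int r^{-2}v^2,\]
and apply $\Theta(\R)=1$ to $\phi$.

Put $a=A/(2\pi ex)$ and $z=\Theta_m^{2/m}y/x$. The three inequalities give $B/(2\pi ex)\geq mz$ and
\begin{equation}
a\geq(m+1)\big(\Theta_m^{-2}z^m\big)^{\frac1{m+1}},\qquad a\geq1+\frac{m-2}{m-1}\,mz.\label{twobounds}
\end{equation}
With $\eta=0.7$, it suffices to show that
\begin{equation}
a+(\beta-1)mz\geq(m+1)\big(\eta\,(\beta z)^m\big)^{\frac1{m+1}}\qquad\text{for all }\beta\geq1.\label{goal}
\end{equation}
Suppose first that $z\geq\eta$. Then \eqref{goal} holds for $\beta=1$ by \eqref{twobounds}, and its left hand side grows at least as fast in $\beta$ as its right hand side.

Now let $z\leq\eta$. The right hand side of \eqref{goal} is at most $\eta+m\beta z$, so we only need $a-mz\geq\eta$. For $z\leq z_0:=0.3\,(m-1)/m$ this follows from the second bound in \eqref{twobounds}. For $z_0\leq z\leq\eta$ we use the first bound. The function
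\[G(z)=(m+1)\big(\Theta_m^{-2}z^m\big)^{\frac1{m+1}}-mz\]
is increasing on $[0,1]$, and $G(z_0)\geq\eta$ is equivalent to
\[\Theta_m^{-2}\Big(1-\frac1m\Big)^m\geq0.3\,\Big(1+\frac1{3(m+1)}\Big)^{m+1}.\]
By \eqref{stirling} the left hand side exceeds $\frac12e^{-1/12}>0.46$. The right hand side is less than $0.3\,e^{1/3}<0.42$.
\end{proof}

\section{Bundles and surgery}
\label{sec:surgery}

Both constructions in this section rest on a localization principle. Let $U_j$ be open subsets of manifolds $(X_j,g^j,h_j)$. We say that they \emph{converge into} $(X,g,h)$ if, after rescaling each of them, they can be identified with open subsets of one relatively compact set in $X$ in such a way that $g^j-g\to0$ in $C^2(U_j)$ and $h_j-h\to0$ in $C^0(U_j)$.

\begin{lem}
\label{patch}
Let $0<\delta<\frac12$. Suppose each $(X_j,g^j,h_j)$ carries a locally finite family of Lipschitz functions $\chi_{j,i}$, supported in open sets $U_{j,i}$, such that
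\[\sum_i\chi_{j,i}^2=1,\qquad4\sum_i|\nabla\chi_{j,i}|^2\leq\delta h_j.\]
Suppose that every sequence $U_{j,i(j)}$ with $j\to\infty$ has a subsequence which either consists of $\theta$-admissible sets or converges into a $\theta$-admissible manifold. Then for large $j$, inequality \eqref{adm} holds on $X_j$ with its right hand side multiplied by $1-2\delta$.
\end{lem}
\begin{proof}
We claim that for large $j$, inequality \eqref{adm} holds on every $U_{j,i}$ with the factor $1-\delta$. Otherwise there is a sequence of counterexamples converging into a $\theta$-admissible $(X,g,h)$. Write $\vol_{g^j}=\varphi_j^2\vol_g$, so that $\varphi_j\to1$ in $C^1$. On a relatively compact subset of $X$ the scalar curvature is bounded and $h$ has a positive lower bound. There $\F_g$ dominates a multiple of the squared $H^1$-norm. Hence, uniformly in $v$,
\[\F_{g^j}(v)\geq(1-o(1))\,\F_g(\varphi_jv).\]
Moreover $\|v\|_{g^j}=\|\varphi_jv\|_g$ and $|\Ent_{g^j}(v)-\Ent_g(\varphi_jv)|\leq\sup|\log\varphi_j^2|$. This is a contradiction, and the claim follows.

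Fix a large $j$ and drop it from the notation. Let $\|v\|=1$ and $v_i=\chi_iv$. Then
\[\F(v)=\sum_i\F(v_i)-4\int\sum_i|\nabla\chi_i|^2v^2\geq\sum_i\Big(\F(v_i)-\delta\int hv_i^2\Big)\geq\frac{1-2\delta}{1-\delta}\sum_i\F(v_i).\]
Convexity of $t\log t$ gives $\Ent(v)\leq\sum_i\|v_i\|^2\,\Ent(v_i)$. Convexity of the exponential then gives $\N(v)\leq\sum_i\N(v_i)$. The assertion follows by applying the claim to each $v_i$.
\end{proof}

We shall use the following standard partitions. On a compact Riemannian manifold $B$, possibly with boundary, there are for each small $\eta>0$ Lipschitz functions $\psi_i$, supported in open balls of radius $\eta$, with
\begin{equation}
\sum_i\psi_i^2=1,\qquad\sum_i|\nabla\psi_i|^2\leq C_B\,\eta^{-2}.\label{balls}
\end{equation}
The constant $C_B$ does not depend on $\eta$.

\begin{prop}
\label{bundle}
Let $(F,g_F)$ be a closed, connected Einstein manifold with $E>0$. Let $M\to B$ be a bundle with fibre $F$ over a closed manifold, whose structure group acts isometrically. Then $\Theta(M)\geq\Theta(g_F)$.
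\end{prop}
\begin{proof}
Choose a connection and a metric on $B$. Equip $M$ with the associated submersion metric with fibres $\eps^2g_F$, and put $h=\eps^{-2}\scal_F$. Given $\delta$, pull back the partition \eqref{balls} with $\eta=b\eps$, where $b$ is so large that $4C_B\leq\delta b^2\scal_F$. As $\eps\to0$, the preimages of the balls converge into $(\R^k\times F,\scal_F)$, where $k=\dim B$. This space is $\Theta(g_F)$-admissible by Lemma~\ref{product}. Now apply Lemma~\ref{patch} and let $\delta\to0$.
\end{proof}

Next we join Euclidean space to a cylinder. Fix a smooth function $\gamma:\R\to[0,1]$ with $\gamma=0$ on $(-\infty,0]$ and $\gamma=1$ on $[1,\infty)$. For $L>0$ let $Z_L$ be $\R\times S^m$ with the metric
\[g_Z=f^2(ds^2+g_m),\qquad f(s)=\exp\int_0^s\gamma(t/L)\,dt.\]
The part $\{s\leq0\}$ is a cylinder of radius one. The part $\{s\geq L\}$ is isometric to $\{|x|\geq f(L)\}\subset\R^{m+1}$, with $f=|x|$.

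\begin{lem}
\label{neck}
For $m\geq2$ and large $L$, the space $Z_L$ with $h=\frac12f^{-2}$ is $\theta_0$-admissible.
\end{lem}
\begin{proof}
Choose $0<\delta\leq\frac14$ with $(1-2\delta)^{(m+1)/2}\theta_1\geq\theta_0$. Take functions $\chi_i(s)$, supported in intervals of a fixed large length, with $\sum\chi_i^2=1$ and $4\sum\chi_i'^2\leq\delta$. Then $4\sum|\nabla\chi_i|^2\leq\delta f^{-2}$. As $L\to\infty$, every sequence of the corresponding pieces, equipped with $f^{-2}$, has a subsequence converging into some $(C_c,f^{-2})$. Proposition~\ref{cone} and Lemma~\ref{patch} finish the proof.
\end{proof}

\begin{satz}[Surgery Estimate]
\label{surgery}
Let $M'$ be obtained from a closed, possibly disconnected manifold $M^n$ by a surgery of codimension at least three. Then
\[\Theta(M')\geq\min\{\Theta(M),\theta_0\}.\]
\end{satz}
\begin{proof}
Let $g$ be a metric on $M$ with $\Theta(g)>0$, and put $\theta=\min\{\Theta(g),\theta_0\}$. Let $S\subset M$ be the surgery sphere, of dimension $k$, and let $m=n-k-1\geq2$. Denote by $r$ the minimum of $1$ and the distance from $S$.

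Jensen's inequality gives $\Ent(v)\geq-\log\Vol(g)$. So $\F$ dominates a multiple of the squared $L^2$-norm, and hence of the squared $H^1$-norm. By Hardy's inequality in codimension at least three, there is a constant $\kappa\in(0,\frac12]$ such that $(M\setminus S,g,\kappa r^{-2})$ is $\theta$-admissible.

We may take the framing of $S$ to be orthonormal. The normal exponential map then identifies a neighborhood of $S$ with a subset of $S\times\R^{m+1}$. There $r=|x|$, and the smooth metrics $g$ and $g_S+dx^2$ agree along $S$. Fix $Z=Z_L$ as in Lemma~\ref{neck} and put $a=f(L)$. Fix also a disc $D^{k+1}$ with boundary $S$, and a metric $g_D$ that equals $g_S+dt^2$ near the boundary. For small $\eps>0$ we obtain a smooth metric on $M'$ by gluing three parts:
\begin{enumerate}
\item the set $\{r\geq a\eps\}\subset M$ with the metric $\zeta g+(1-\zeta)(g_S+dx^2)$, where $\zeta$ is a fixed cut-off function of $r/(a\eps)$ that vanishes for $r\leq2a\eps$ and equals $1$ for $r\geq3a\eps$;
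\item the neck $S\times[0,L]\times S^m$ with the metric $g_S+\eps^2g_Z$;
\item the handle $D\times S^m$ with the metric $g_D+\eps^2g_m$.
\end{enumerate}
Let $\rho$ be the continuous function equal to $r$, $\eps f$ and $\eps$ on the respective parts, and put $h=\kappa\rho^{-2}$.

We now choose the partition, depending on two constants $\ell,b>0$. Let $\alpha=\pi/2$ on the second and third part and for $r\leq4a\eps$. Let $\alpha=0$ for $r\geq4ae^\ell\eps$, and let $\alpha$ be affine in $\log r$ in between. Let $K$ be the union of the second part, the third part and $\{r<5ae^\ell\eps\}$. The projections of the handle to $D$, and of the rest of $K$ to $S=\partial D$, define a map $\pi_D:K\to D$. It is $2$-Lipschitz for small $\eps$. Take $\psi_i$ on $D$ as in \eqref{balls} with $\eta=b\eps$, and consider the functions
\[\cos\alpha,\qquad\sin\alpha\cdot(\psi_i\circ\pi_D).\]
Their squares add up to $1$. Their squared gradients add up to zero outside $K$, and on $K$ to at most
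\[\frac4{\ell^2\rho^2}+\frac{4C_D}{b^2\eps^2}.\]
Since $\rho\leq5ae^\ell\eps$ on $K$, for any given $\delta$ we can choose first $\ell$ and then $b$, independently of $\eps$, so that four times this sum is at most $\delta h$.

The function $\cos\alpha$ is supported in $\{r>3a\eps\}$. The metric is unchanged there, so this set is $\theta$-admissible. The other functions are supported in preimages of balls of radius $b\eps$. Multiply the metric by $\eps^{-2}$ and let $\eps\to0$. Then $S$ and $D$ become flat on these balls, and the interpolation in the first part differs from the product metric by $O(\eps)$ in $C^2$. So a subsequence of the preimages converges into $(\R^k\times Z,\kappa f^{-2})$. This includes balls deep inside $D$, whose limits embed in the cylindrical end. The limit space is $\theta$-admissible by Lemmas~\ref{neck} and~\ref{product}. Lemma~\ref{patch} gives $\Theta(M')\geq(1-2\delta)^{n/2}\theta$, and $\delta$ was arbitrary.
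\end{proof}

\section{Volume and the first eigenvalue}
\label{sec:volume}

We turn to upper bounds for $V(g)$. Let $x$ denote the height function on a unit sphere. For $0\leq\eps<1$, let $\mu(\eps)$ be the first Dirichlet eigenvalue of the cap $\{x>-\eps\}$ in $S^{n+2}$. The following is a variant of Cheng's comparison theorem \cite{Ch}. Equality holds for $\RP^n$ with $\eps=0$.

\begin{lem}
\label{cheng}
Let $(M^n,g)$ be closed and connected with $\Ric\geq(n-1)g$. If $\Vol(g)$ is at least the volume of the cap $\Omega=\{x>-\eps\}$ in $S^n$, then $\lambda_1\leq n+\mu(\eps)$.
\end{lem}
\begin{proof}
Write $\mu=\mu(\eps)$ and $\Lambda=n+\mu$. The positive Dirichlet eigenfunction $\phi(x)$ solves $(1-x^2)\phi''-(n+2)x\phi'=-\mu\phi$. Let $\psi(x)=\int_{-\eps}^x\phi$ for $x\geq-\eps$, and $\psi=0$ otherwise. Integrating the equation gives
\[(1-x^2)\psi''-nx\psi'=-\Lambda(\psi-b)\qquad\text{on }(-\eps,1]\]
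for some constant $b$. Thus $\psi-b$ is a Neumann eigenfunction on $\Omega$, and $\int_\Omega\psi=b\Vol(\Omega)$. In particular $b>0$.

Fix $o\in M$ and put $u=\psi(\cos d(o,\cdot))$. The function $\psi$ is $C^1$ and nondecreasing, so Laplacian comparison applies to $u$ in the weak sense. Testing with $u$ gives
\[\int_M|\nabla u|^2\leq\Lambda\Big(\int_Mu^2-b\int_Mu\Big).\]
Volume comparison gives $\int_Mu\leq\int_\Omega\psi\leq b\Vol(g)$. Hence
\[\int_M|\nabla u|^2\leq\Lambda\Big(\int_Mu^2-\frac1{\Vol(g)}\Big(\int_Mu\Big)^2\Big).\]
Since $u$ is not constant, $\lambda_1\leq\Lambda$.
\end{proof}

\begin{prop}
\label{volume}
Let $(M^n,g)$ be a closed, connected Einstein manifold with $\lambda_1\geq2E>0$. Then $V(g)<0.609$ if $n\geq18$, and $V(g)<0.7$ if $n\geq10$.
\end{prop}
\begin{proof}
Normalize $E=n-1$. With respect to the normalized volume of $S^j$, the function $x$ has the density $c_j(1-x^2)^{(j-2)/2}$. The constants $c_j$ increase with $j$ and satisfy $c_jc_{j+1}=j/2\pi$. Given $0<t<1/2$, put $\eps=t\sqrt{2\pi/n}$ and $N=n+2$. Then $c_n\eps<t<c_N\eps$. In particular the cap $\{x>-\eps\}$ fills less than the fraction $\frac12+t$ of $S^n$.

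We estimate $\mu(\eps)$ with the test function $y=\max\{x+\eps,0\}$ on $S^N$. Let $\langle\cdot\rangle$ denote the mean value over $S^N$, and put $P=\langle xy\rangle$ and $Q=\eps\langle y\rangle$. Integration by parts gives $\langle|\nabla y|^2\rangle=NP$, and clearly $\langle y^2\rangle=P+Q$. So $\mu(\eps)<n-2$ as soon as $4P<(n-2)Q$.

On the cap we have $|\nabla y|^2=1-x^2$. Moreover $\langle\max\{x,0\}\rangle=c_N/N$. Therefore
\[P\leq\frac1{2(N+1)}+\frac{c_N\eps}N,\qquad Q\geq\frac{c_N\eps}N+\frac{\eps^2}2.\]
For $n\geq6$ it is thus sufficient that
\[\frac2{n+3}<t\,\frac{n-6}{n+2}+\pi t^2\,\frac{n-2}n.\]
The left hand side decreases with $n$ and the right hand side increases. For $(n,t)=(18,0.109)$ the inequality reads $0.0952\ldots<0.0985\ldots$, and for $(n,t)=(10,0.2)$ it reads $0.153\ldots<0.167\ldots$\,. In either range, $V(g)\geq\frac12+t$ would imply $\lambda_1<2(n-1)$ by Lemma~\ref{cheng}.
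\end{proof}

\section{Results and discussion}
\label{sec:results}

\subsection{Lower bounds}

We need three facts from bordism theory. All manifolds in them are closed and of dimension $n\geq5$.
\begin{enumerate}
\item Let $M$ be simply connected. Suppose $M$ is spin and spin bordant to $M_0$, or that $M$ is not spin and is oriented bordant to $M_0$. Then $M$ arises from $M_0$ by finitely many surgeries of codimension at least three \cite{GL}.
\item A spin manifold of positive scalar curvature has vanishing $\alpha$-invariant \cite{Hi}. It is therefore spin bordant to the total space of an $\HP^2$-bundle with structure group $\mathrm{PSp}(3)$ \cite{St,KS}.
\item Every oriented manifold is oriented bordant to the total space of a $\CP^2$-bundle whose structure group acts by isometries of the Fubini--Study metric \cite{Fu}.
\end{enumerate}
The base of these bundles may be disconnected. For the zero bordism class one may take $S^n$ instead.

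\begin{satz}
\label{lower}
Let $M^n$, $n\geq5$, be a closed, simply connected manifold that admits a metric of positive scalar curvature. Then
\[\Theta(M)\geq\frac9{2e^2}\qquad\text{and}\qquad Y(M)\geq\Big(\frac9{2e^2}\Big)^{2/n}Y(S^n).\]
\end{satz}
\begin{proof}
By the above, $M$ arises by surgeries of codimension at least three from a manifold $M_0$ which is a sphere, an $\HP^2$-bundle or a $\CP^2$-bundle. Lemma~\ref{einstein} and Proposition~\ref{bundle} give $\Theta(M_0)\geq\theta_0$. Theorem~\ref{surgery} gives $\Theta(M)\geq\theta_0$, and Theorem~\ref{yamabe} converts this into the bound on $Y(M)$.
\end{proof}

By \eqref{obata}, a simply connected supreme Einstein manifold with $E>0$ and $n\geq5$ must therefore have $V(g)\geq\theta_0$. It has more than three fifths of the volume of the sphere, whatever its dimension.

\subsection{Stable Einstein metrics}

\begin{satz}
\label{main}
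Let $(M^n,g)$ be a closed, simply connected Einstein manifold with $E>0$ which is not a round sphere.
\begin{enumerate}
\item If $n\geq18$ and $\lambda_1\geq2E$, then $Y(M,[g])<Y(M)$. This applies in particular if $g$ is dynamically stable.
\item If $n\geq10$, then $g$ does not maximize $\nu$ among all metrics on $M$.
\end{enumerate}
\end{satz}
\begin{proof}
In the first case Proposition~\ref{volume} gives $V(g)<0.609<\theta_0$. The claim follows from \eqref{obata} and Theorem~\ref{lower}.

In the second case suppose that $g$ maximizes $\nu$. Then $\lambda_1\geq2E$ by the second variation formula \cite{CHI}. Lemma~\ref{einstein}, Proposition~\ref{volume} and \eqref{stirling} give $\Theta(g)<0.7\sqrt{2/e}<\theta_0$. This contradicts Theorem~\ref{lower}.
\end{proof}

\begin{kor}
\label{standard}
Let $G/H$ be a simply connected, non-symmetric homogeneous space of dimension at least $18$, with $G$ compact and simple, whose standard metric is Einstein. Then this metric is not supreme.
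\end{kor}
\begin{proof}
By \cite{LT}, the inequality $\lambda_1\geq2E$ fails for only six simply connected spaces of this kind, without any restriction on the dimension. Five of them have dimension at most $14$. The sixth is $\mathrm F_4/\mathrm{Spin}(8)$, which is unstable \cite{LW}.
\end{proof}

The stable spaces in \cite{Sch} all satisfy the dimension assumption, except for the round spheres $\mathrm G_2/\mathrm{SU}(3)$ and $\mathrm{Spin}(7)/\mathrm G_2$. Each of them is thus a local maximum of the Yamabe constant but not a global one.

In the K\"ahler case no restriction on the dimension is needed.

\begin{kor}
\label{kaehler}
A closed K\"ahler--Einstein manifold with $E>0$ and complex dimension $d\geq2$ is supreme if and only if it is $\CP^2$.
\end{kor}
\begin{proof}
The Fubini--Study metric on $\CP^2$ is supreme \cite{LeB}. Conversely, let $(M,g)$ be supreme. Then $M$ is a Fano manifold, hence simply connected. We have $b_2(M)=1$, since otherwise a primitive harmonic $(1,1)$-form makes $g$ unstable \cite{CHI}. This settles $d=2$.

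Let $d\geq3$. Lemma~\ref{einstein} gives $\Theta(g)=c_1^d/(e^d\,d!)$, and \eqref{stirling} gives $\Theta(g_{2d})>0.818$. If $d\geq4$, we use Fujita's bound $c_1^d\leq(d+1)^d$ \cite{Fj}. The numbers $(d+1)^d/(e^d\,d!)$ decrease with $d$, so $\Theta(g)<0.477$ and $V(g)<0.59$. If $d=3$ and $M\neq\CP^3$, then $c_1^3\leq54$ by the classification of Fano threefolds with $b_2=1$ \cite{IP}, so $V(g)<0.55$. Both cases contradict $V(g)\geq\theta_0$.

Finally, $\CP^3$ has $V(g)<0.65$. It is a linear $S^2$-bundle over $S^4$, so Proposition~\ref{bundle} and Theorem~\ref{yamabe} give $Y(\CP^3)\geq(2/e)^{1/3}\,Y(S^6)$. As $2/e>0.65$, it is not supreme either.
\end{proof}

\subsection{Outlook}

Theorem~\ref{main} does not exclude every supreme metric. A simply connected, non-round example with $E>0$ and $n\geq18$ would have to satisfy $\LL\geq2E$ on traceless transverse tensors, while at the same time $\lambda_1<2E$ and $V(g)\geq\theta_0$. We know of no such manifold, but have not been able to rule one out. The thresholds $18$ and $10$ come from the test function in Proposition~\ref{volume} and the size of $\theta_0$, and we do not expect them to be optimal.

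Another open matter is the constant in Theorem~\ref{lower}. It is the density of $\CP^2$, which enters through the generators of the oriented bordism ring. Deciding whether it can be improved in high dimensions would require upper bounds for positive Yamabe invariants, about which the present method says nothing.

\end{document}
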